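\documentclass[a4paper]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage[british]{babel}
\usepackage{amssymb,enumitem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{fact}[lem]{Fact}
\newtheorem{obs}[lem]{Observation}
\newtheorem{question}[lem]{Question}
\newtheorem*{claim}{Claim}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sg}[1]{\langle #1\rangle}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\AGL}{AGL}
\let\phi\varphi

\title{Finitely presented sharply $2$-transitive groups of characteristic $0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

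\begin{document}

\begin{abstract}
We construct finitely presented non-split sharply $2$-transitive groups of characteristic $0$. In such a group all ordered pairs of distinct involutions are conjugate. This answers the sharply $2$-transitive case of a question of de la Nuez Gonz\'alez and Sullivan, whose finitely presented examples have characteristic $2$. We show further that a finitely generated group without involutions has solvable word problem if and only if it embeds in one of these groups. Our examples are ascending HNN extensions of a group which contains a Higman embedding of a copy of itself.
\end{abstract}

\maketitle

\section{Introduction}

A group action is \emph{sharply $2$-transitive} if it is regular on ordered pairs of distinct points. The basic example is the action of $\AGL(1,F)$ on a field $F$. A sharply $2$-transitive group is \emph{split} if it has a non-trivial abelian normal subgroup, or equivalently if it is the affine group of a near-field.

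The involutions of a sharply $2$-transitive group are all conjugate. If they fix no point, the action has \emph{characteristic $2$}. Otherwise, the map sending an involution to its fixed point identifies the action with conjugation on the set of involutions. The products of two distinct involutions, called \emph{translations}, are then all conjugate. The characteristic is their order, or $0$ if this order is infinite (see \cite[Section 4]{Ten26}). So in characteristic $0$ the notion is purely algebraic: the group acts regularly by conjugation on its ordered pairs of distinct involutions, and translations have infinite order.

This paper concerns the following question from the final section of \cite{NS25}, where it is also posed for sharply $3$-transitive groups.

\begin{question}\label{q:main}
Can an infinite non-split sharply $2$-transitive group of characteristic other than $2$ be finitely presented?
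\end{question}

\subsection{Background: non-split groups}

The first non-split examples are due to Rips, Segev and Tent \cite{RST17}, and have characteristic $2$. Rips and Tent \cite{RT19} obtained characteristic $0$. Andr\'e and Tent \cite{AT23} then found simple examples, and Andr\'e and Guirardel \cite{AG24} found finitely generated simple ones. Large odd characteristics were reached in \cite{AAT25}.

Building on the partial actions of Tent and Ziegler \cite{TZ16}, de la Nuez Gonz\'alez and Sullivan \cite{NS25} gave finitely presented examples of characteristic $2$. Their groups are virtually free, and all the work lies in choosing the action. In characteristic $0$ there is no action to choose. The group must also contain a copy of $\Q$, so a finitely presented example cannot be hyperbolic, residually finite or linear. The constructions of \cite{RT19,AT23,AG24} impose a separate relation for each of infinitely many pairs of involutions, and give no finite presentation.

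\subsection{Background: Higman embeddings}

Higman's theorem \cite{Hig61} makes any recursively enumerable set of relations a consequence of finitely many, at the price of enlarging the group. Three things prevent us from simply applying it. Firstly, the usual proofs give the embedded group a large centraliser, whereas we need two distinct involutions to have trivial common centraliser. Secondly, the enlarged group has new pairs of involutions, which must be made conjugate in turn. Thirdly, we may only conjugate $(i,j)$ to a standard pair once we know that $i\neq j$, and this depends on the presentation that we are in the middle of writing.

For the first difficulty we use the idea of \emph{noise}, which Wagner \cite{Wag24} introduced to construct malnormal Higman embeddings. We need bounds that are not stated there, and give an algebraic version based on Higman's rope trick. For the second we pass to an ascending HNN extension, as Ol'shanskii and Sapir did in \cite{OS02}, and use Kleene's recursion theorem. The third is resolved by a contraction estimate: a relation in our group follows from relations of half the weight in its embedded copy.

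\subsection{Main results}

\begin{thmx}\label{t:main}
Let $\Gamma$ be a countable group with solvable word problem and no involutions. Then $\Gamma$ embeds in a finitely presented non-split sharply $2$-transitive group of characteristic $0$.
\end{thmx}

Taking $\Gamma$ trivial answers Question \ref{q:main}. The hypothesis on the word problem cannot be dropped:

\begin{corx}\label{c:wp}
A finitely generated group without involutions has solvable word problem if and only if it embeds in a finitely presented sharply $2$-transitive group of characteristic $0$.
\end{corx}

This is an analogue of the Boone--Higman conjecture, recently proved in \cite{Ope26}, with sharp $2$-transitivity in place of simplicity. We do not use that result. Our groups map onto $\mathbb{Z}$, so they are not simple, and we prove nothing about odd characteristic or sharp $3$-transitivity.

\subsection{Structure of the paper}

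Section \ref{s:notation} fixes notation and states the results we quote. Section \ref{s:higman} constructs the Higman embedding. In Section \ref{s:good} we combine it with the free extensions of \cite{RT19,AT23} to define an operation $\Phi$ on groups. Section \ref{s:contraction} shows that $\Phi$ is a contraction, and Section \ref{s:decision} solves the decision problems we need. In Section \ref{s:main} we find a fixed point of $\Phi$ and deduce the main results. Section \ref{s:questions} lists some open questions.

\section{Notation and conventions}\label{s:notation}

We write $g^h=h^{-1}gh$, and $\ell(w)$ for the length of a word $w$. A \emph{pair} is an ordered pair of distinct involutions. For a pair $(i,j)$ in a group $P$, with $ij$ of infinite order, $E_P(i,j)$ denotes the commensurator of $\sg{ij}$ in $P$. It contains $i$, $j$ and the centraliser of $ij$.

Throughout, $B=\AGL(1,\Q)$, and $t,t'\in B$ are the maps $x\mapsto -x$ and $x\mapsto 1-x$. The group $B$ acts regularly on its pairs. The sign of the linear part gives a homomorphism $\sgn:B\to\{\pm1\}$.

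A \emph{weighted alphabet} for a group is a symmetric family of generators with non-negative integer weights. The weight $|w|$ of a word is the sum of the weights of its letters, and the \emph{norm} $\|g\|$ is the least weight of a word representing $g$. An epimorphism $X\to\bar X$ is \emph{$\sigma$-injective}, for a given weighted alphabet of $X$, if every word of weight at most $\sigma$ which is trivial in $\bar X$ is trivial in $X$.

A \emph{program} is a Turing machine with two output tapes, identified with its index $e$. At step $\tau$ it completes at most one output word, and this word has length at most $\tau$. By the recursion theorem \cite[Chapter 11]{Rog67}, a program may be assumed to know its own index.

We use Bass--Serre theory \cite{Ser80} freely, together with the following results.

\begin{fact}[\cite{BORS02}]\label{f:bors}
Every finitely generated group with solvable word problem is an undistorted subgroup of a finitely presented group with a recursive isoperimetric function, and hence with solvable word problem.
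\end{fact}

\begin{fact}[\cite{Rip82}]\label{f:rips}
Every finitely presented group is the quotient of a finitely presented torsion-free $C'(1/6)$ group by a finitely generated normal subgroup.
\end{fact}

\begin{fact}[{\cite[Chapter V, \S\S9--10]{LS77}}]\label{f:sc}
Consider the quotient of a free product by a symmetrised set of relators which satisfies $C'(1/12)$ and contains no proper power. The factors embed in the quotient, and each element of finite order is conjugate into a factor. The normal form of a non-trivial element of the kernel contains more than three quarters of a relator.
\end{fact}

\section{A malnormal Higman embedding with linear bounds}\label{s:higman}

\subsection{Adding noise}

For $n\geq1$, let
\[u_n=\prod_{m=1000n+1}^{1000n+1000}a_3(a_1a_2)^m.\]
This is a positive word of length at least $2\cdot10^6n$, in which adjacent letters are distinct. A subword with two occurrences of $a_3$ determines both $n$ and its own position. So a subword of $u_n$ which occurs elsewhere in the family has length less than $\ell(u_n)/200$.

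\begin{defn}
Let $K$ be a group without involutions, with a finite symmetric generating set. Take copies $K_1,K_2,K_3$ of $K$, and write $k_i$ for the copy of $k$ in $K_i$. Let $K$ act on
\[U=K_1\ast K_2\ast K_3\ast\sg{a_1}\ast\sg{a_2}\ast\sg{a_3}\]
by fixing each $K_i$ pointwise and setting $k(a_i)=a_ik_i$. Put $W=U\rtimes K$.

Let $H$ be a group without involutions, generated by a sequence $y_1,y_2,\ldots$, possibly with repetitions. Define $V(H)$ to be the quotient of $W\ast H$ by the relations $y_n=u_n$ for $n\geq 1$. A weighted alphabet for $H$ is \emph{adapted} if each $y_n$ is given by a word of weight at most $n$.
\end{defn}

The kernel of the projection $V(H)\to K$ is the quotient of the free product of $U$ and the groups $kHk^{-1}$, $k\in K$, by the relators
\[(ky_nk^{-1})^{-1}\,k(u_n)\qquad(k\in K,\ n\geq1).\]
A piece of more than a few syllables determines $k$ and the orientation of the relator. Up to a bounded number of syllables, it then consists of at most three repeated subwords of the family $(u_n)$, transformed by $k$. So these relators satisfy $C'(1/12)$.

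\begin{lem}\label{l:V}
The group $V(H)$ has no involutions, and contains $H$ as a malnormal subgroup. Its word problem is solvable, uniformly, given those of $K$ and $H$.
\end{lem}
\begin{proof}
Everything except malnormality follows from Fact \ref{f:sc} and Dehn's algorithm. For malnormality, suppose that $hmh'm^{-1}=1$ in the kernel, where $h,h'$ are non-trivial elements of two of the factors $kHk^{-1}$. Take $m$ shortest in its double coset with respect to these factors. We must show that $m=1$ and that the factors coincide.

If not, the cyclic word $hmh'm^{-1}$ contains three quarters of a relator. Among any three consecutive syllables of a relator there is a letter $a_i^{\pm1}$, and all such letters in a relator have the same sign. So the subword cannot extend for three syllables on both sides of $h$, or on both sides of $h'$. Hence $m$ contains more than half of a relator and can be shortened, a contradiction.
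\end{proof}

A \emph{marked relation} is a cyclic word representing $1$ in which at most two letters, the \emph{marks}, are arbitrary elements of $H$. It is \emph{degenerate} if it has two marks and the arcs between them represent elements of $H$. A \emph{$U$-letter} is an element $k(x)^{\pm1}$, where $k\in K$ and $x$ is a generator of $U$.

\begin{lem}\label{l:dehn}
Fix an adapted alphabet for $H$. Let $w$ be a marked relation in $V(H)$ whose unmarked letters are letters of $H$, generators of $K$ (of weight $0$) and $U$-letters (of weight $2$). Let $\nu$ be the total weight of the unmarked letters.
\begin{enumerate}
\item If $w$ has no marks, it follows from the relations of $W$, the relations $y_n=u_n$, and relations of $H$ of weight at most $\nu$.
\item If $w$ is not degenerate, each mark has norm at most $\nu$ in $H$.
\end{enumerate}
\end{lem}
\begin{proof}
Move the generators of $K$ to one end, where they cancel, and run Dehn's algorithm on the resulting cyclic word. Write each syllable from a factor $kHk^{-1}$ as a word in letters of $H$ and marks. Define the \emph{potential} to be the number of syllables from factors of $U$ plus the weight of the unmarked letters of $H$. Initially it is at most $\nu$. It does not increase when syllables are merged, or when a trivial syllable is deleted.

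A step using the relator with index $n$ replaces nearly three quarters of it, consisting of whole syllables, by the remainder. It removes a net total of more than $n$ syllables from factors of $U$. It either inserts $y_n^{\pm1}$, or deletes a syllable equal to $y_n^{\pm1}$, or uses the relation $y_n=1$. So the potential does not increase, and each relation of $H$ used has unmarked weight at most $\nu$. This proves (i).

Until a mark is deleted, the values of the arcs between the marks do not change. So in a non-degenerate relation the marks never lie in the same syllable. Each mark is eventually deleted, by a relation of $H$ in which it is the only mark. This proves (ii).
\end{proof}

\subsection{A universal group}

For $d\geq1$ and a program $e$, let $L_{d,e}$ have generators $f_1,\ldots,f_d,f'_1,f'_2,f'_3$. It has the relator $r\cdot u_\tau(f'_1,f'_2,f'_3)$ whenever $e$ outputs on its first tape, at step $\tau$, a non-empty positive word $r$ in $f_1,\ldots,f_d$. This is a $C'(1/6)$ presentation without proper powers, whose relators of a given length can be computed. So the groups $L_{d,e}$ are torsion-free and have uniformly solvable word problem.

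\begin{lem}\label{l:K}
There are a finitely presented group $K$ without involutions and with solvable word problem, and a constant $C_1\geq 1$, with the following property. Each $L_{d,e}$ embeds in $K$, by a map computable from $(d,e)$, so that word lengths in $L_{d,e}$ are at most $C_1$ times word lengths in $K$.
\end{lem}
\begin{proof}
Let $H$ be the free product of all the $L_{d,e}$, with their generators enumerated as the $y_n$. Let $L=V(H)$, formed with trivial $K$. By Lemma \ref{l:V} and Lemma \ref{l:dehn}(ii), the group $L$ is finitely generated, has solvable word problem and no involutions, and contains each $L_{d,e}$ with lengths shortened by a factor of at most $2$. It therefore suffices to embed $L$ in a suitable $K$ without distortion.

Embed $L$ in a finitely presented group $K'$ by Fact \ref{f:bors}. To remove any torsion in $K'$, take $\psi:R\to K'$ from Fact \ref{f:rips}. The subgroup $\tilde L=\psi^{-1}(L)$ is finitely generated and has decidable membership problem. Define
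\[K=\sg{R\times L,\ \zeta\mid (g,1)^\zeta=(g,\psi(g))\text{ for }g\in\tilde L}.\]
This HNN extension has no involutions, and has solvable word problem.

It is finitely presented by the rope trick. Indeed, generate $\tilde L$ by generators of $\ker\psi$ and lifts of the generators of $L$. A relator of $L$, evaluated on the lifts, is equal in $R$ to a word in the generators of $\ker\psi$. Conjugating this equality by $\zeta$ yields the relator itself.

Finally, a word representing an element of $L$ is a product of generators of $R\times L$ and subwords representing elements $(g,1)$ or $(g,\psi(g))$. Here $g$ is the image of the subword under the retraction $K\to R$. As $L$ is undistorted in $K'$, the length of $\psi(g)$ in $L$ is linearly bounded by the length of the subword.
\end{proof}

\subsection{The embedding}

From now on $K$ is the group of Lemma \ref{l:K}. Choose $d$ and a bijection $\delta$ from $\{f_1,\ldots,f_d\}$ to the set consisting of the $a_i$ and the generators of the $K_i$. Put $\delta(f'_i)=1$, and write $L_e=L_{d,e}\leq K$. For each generator $f$ of $L_e$, let $\hat f=\delta(f)f\in W$. For a word $r$ in these generators, the corresponding product $\hat r$ has the form $\delta(r)\bar r$, where $\delta(r)\in U$ and $\bar r$ is the value of $r$ in $K$.

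\begin{lem}\label{l:write}
Given $e$ and a positive word $u$ in $a_1,a_2,a_3$, one can compute a positive word $r$ in $f_1,\ldots,f_d$ with $\delta(r)=u$.
\end{lem}
\begin{proof}
Suppose that $\delta(r)=u$ and $\delta(f)=a_i$. Then $\delta(rf)=ua_i\bar r_i$. Since $K$ fixes $K_i$, appending letters whose images under $\delta$ spell $\bar r_i^{-1}$ gives a word with image $ua_i$.
\end{proof}

\begin{defn}
We say that $H$ \emph{satisfies $e$} if $\delta(r)=1$ in $V(H)$ for each relator $r$ of $L_e$. In this case $f\mapsto\hat f$ extends to a homomorphism $L_e\to V(H)$, which is injective because it lifts the inclusion $L_e\leq K$. Let $\cZ_e$ be the finite set of relations $f^z=\hat f$, and define
\[M(H)=\sg{V(H),z\mid\cZ_e}.\]
For arbitrary $H$, we also put $M^\circ(H)=V(H)\ast\sg z$. Both groups are generated by the finite set $\Sigma_0$ consisting of $z$ and the generators of $W$.
\end{defn}

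\begin{obs}\label{o:rope}
The finitely many relations of $W$, together with $\cZ_e$, imply $\delta(r)=1$ for each relator $r$ of $L_e$: they give $1=\bar r^{\,z}=\hat r=\delta(r)$.
\end{obs}

Put $C_0=4C_1+2$. Given an adapted alphabet for $H$, we extend it to $M(H)$ by giving each letter of $\Sigma_0$ weight $C_0$. It matters below that the letters of $H$ keep their weights exactly.

\begin{prop}\label{p:M}
The following hold for $M(H)$, and likewise for $M^\circ(H)$.
\begin{enumerate}
\item $M(H)$ has no involutions, and $H$ is malnormal in it. Its word problem is solvable, uniformly in $e$, given that of $H$.
\item In a non-degenerate marked relation, the norm in $H$ of each mark is at most the total weight of the unmarked letters. In particular, the norms of $H$ and $M(H)$ agree on $H$.
\item If $H\to\bar H$ is $\sigma$-injective, where $\bar H$ has no involutions, then so is $M(H)\to M(\bar H)$.
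\end{enumerate}
\end{prop}
\begin{proof}
The projection to $K$ kills $H$ and is injective on both associated subgroups. So a non-trivial element of $H$ fixes only one vertex of the Bass--Serre tree, and malnormality follows from Lemma \ref{l:V}. To test whether $v\in V(H)$ lies in an associated subgroup, project it to $K$, test whether the image $l$ lies in $L_e$, and compare $v$ with $l$ or $\hat l$. This gives (i).

For (ii) and (iii), remove the letters $z$ from a relation by Britton's lemma. Suppose a pinch $z^{\mp1}vz^{\pm1}$ contains $j$ generators of $K$, with product $l$. Both $l$ and $\hat l$ can be written with these $j$ generators and at most $C_1j$ $U$-letters, and we replace the pinch by the appropriate word. At every stage, the current word comes from the original by replacing \emph{disjoint} arcs in this way.

Each replacement is justified by a relation $v=l$ or $v=\hat l$ in $V(H)$. By the choice of $C_0$, this relation has weight $\nu$, in the sense of Lemma \ref{l:dehn}, at most the unmarked weight of the original word. The same holds for the final relation without $z$. So Lemma \ref{l:dehn}(i) gives (iii).

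A cyclic relation involving $z$ has two pinches with disjoint interiors, so we can always choose one containing at most one mark. If it contains a mark, Lemma \ref{l:dehn}(ii) bounds that mark, which then disappears. If not, the values of the arcs between the marks are unchanged. Any marks left at the end are bounded by Lemma \ref{l:dehn}(ii).
\end{proof}

\section{Good groups and their extensions}\label{s:good}

Fix $\Gamma$ as in Theorem \ref{t:main}, and let $\Sigma=\Sigma_0\cup\{t\}$. The next definition is a variant of the classes used in \cite{RT19,AT23}. The formulation by commensurators follows \cite{AG24}.

\begin{defn}
A group $P$ generated by $\Sigma$, in which $t$ is an involution, is \emph{good} if:
\begin{enumerate}
\item all involutions are conjugate to $t$, and there is a homomorphism $\sgn:P\to\{\pm1\}$ sending $t$ to $-1$ and $\Sigma_0$ to $1$;
\item for each pair $(i,j)$, the element $ij$ has infinite order and $E_P(i,j)$ embeds in $B$.
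\end{enumerate}
A \emph{list} is a family $(v_\tau)_{\tau\in J}$ of words over $\Sigma$, where $J\subseteq\{1,2,\ldots\}$ and $\ell(v_\tau)\leq\tau$. We put $D_\tau=\sg{t,t^{v_\tau}}$ and $D_0=\sg t$. The list is \emph{separated in $P$} if each $(t,t^{v_\tau})$ is a pair with $E_P(t,t^{v_\tau})=D_\tau$, and the $D_\tau$ are pairwise non-conjugate.
\end{defn}

Let $P$ be good, and fix a list separated in $P$. Define
\[Q=\big\langle (P\ast_{\sg t}B)\ast\Gamma,\ c_\tau\ (\tau\in J)\ \big|\ t^{c_\tau}=t,\ t^{v_\tau c_\tau}=t'\big\rangle,\]
and put $c_\tau=1$ for $\tau\notin J$. This is the fundamental group of a graph of groups with vertex groups $P$, $B$ and $\Gamma$. There is an edge from $P$ to $B$ with group $D_\tau$ for each $\tau\in J\cup\{0\}$, and an edge from $P$ to $\Gamma$ with trivial group. Let $\cS$ be the Bass--Serre tree. Extend $\sgn$ to $Q$ by sending $\Gamma$ and the $c_\tau$ to $1$. Its kernel $H$ has no involutions.

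By \emph{symbols} we mean the generators of $P$, the elements of $B$ and $\Gamma$, the $c_\tau$ for all $\tau\geq1$, and their inverses. Put $\lambda=10^4C_0$. Give the symbols computable positive weights $\omega$, with finitely many symbols of each weight, such that
\[\omega(t)=1,\qquad \omega(x)\geq\lambda\ \ (x\in\Sigma_0),\qquad \omega(c_\tau)\geq\lambda\tau.\]
Enumerate computably all words of sign $1$ in the symbols as $y_1,y_2,\ldots$, repeating the empty word as needed to ensure that $\omega(y_n)\leq n$. This enumeration does not depend on $P$ or the list.

\begin{defn}
Put $\Phi^\circ(P)=Q\ast_HM^\circ(H)$. If $H$ satisfies $e$, put $\Phi(P)=Q\ast_HM(H)$.
\end{defn}

Both groups are generated by $\Sigma$. We write $\phi$ for the inclusion of $P$. It is given by a fixed substitution: $\phi(t)=t$, and for $x\in\Sigma_0$ we have $\phi(x)=u_n$, where $y_n$ is the symbol $x$. Let $\cT$ be the Bass--Serre tree of the amalgam. We call its vertices of type $Q$ \emph{nodes}. They have valency $2$.

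\begin{obs}\label{o:merge}
Suppose $Q$ has a weighted alphabet whose words of sign $1$ form an adapted alphabet for $H$. By Proposition \ref{p:M}(ii), any word in the amalgam can be brought into reduced form without increasing its weight. In particular, an element of $Q$ represented by a word $w$ over $\Sigma$ has $\omega$-norm at most $C_0\ell(w)$.
\end{obs}

A path of length $2$ is \emph{rigid} if it joins two nodes of $\cT$, or lies in $\cS$ and has a $P$-vertex as midpoint. Every path of length $3$ in either tree contains a rigid path.

\begin{lem}\label{l:rigid}
A rigid path in $\cT$ has trivial stabiliser, and each involution fixes exactly one vertex of $\cT$, which is a node. A rigid path in $\cS$ has stabiliser of order at most $2$.
\end{lem}
\begin{proof}
The first statement follows from Proposition \ref{p:M}(i). Suppose that two edge groups $D_\tau^p$ and $D_{\tau'}^{p'}$ at the vertex $P$ have infinite intersection. Their translations are commensurable, so the groups are equal. As the list is separated, $\tau=\tau'$ and the edges coincide. So the stabiliser of a rigid path in $\cS$ is a finite subgroup of a dihedral edge group.
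\end{proof}

A pair $(i,j)$ is \emph{fresh} if $ij$ is hyperbolic on $\cT$, or if the pair is conjugate to a pair of $Q$ whose product is hyperbolic on $\cS$. Two involutions with elliptic product have a common fixed vertex. So a pair fails to be fresh exactly when it is conjugate into $\phi(P)$ or $B$.

\begin{prop}\label{p:good}
Let $P'$ be $\Phi(P)$ or $\Phi^\circ(P)$. Then $P'$ is good, and:
\begin{enumerate}
\item for a fresh pair, $E_{P'}(i,j)$ is the stabiliser of the axis of $ij$, acts faithfully on this axis, and is infinite dihedral;
\item $E_{P'}(t,t')=B$, and if a pair of $P$ has $E_P(i,j)\cong B$, then $E_{P'}(i,j)=E_P(i,j)$;
\item if $X\leq P$ is isomorphic to $B$, then $X$ is not conjugate to the vertex group $B$, and $X^g\leq P$ implies $g\in P$.
\end{enumerate}
\end{prop}
\begin{proof}
Each involution is conjugate into $P$ or $B$, and so to $t$. The sign extends trivially over $\Sigma_0$. A non-trivial element fixes at most one node, so the commensurator of an infinite cyclic subgroup of $Q$ lies in $Q$.

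Let $(i,j)$ be fresh. The commensurator preserves the axis, and $i,j$ act on the axis as reflections. By Lemma \ref{l:rigid}, the pointwise stabiliser of the axis has order at most $2$. If it contained an involution $k$, then $k$ would commute with $i$, and $ik$ would be an involution of sign $1$. So the stabiliser of the axis acts faithfully, which gives (i).

Otherwise we may assume that $(i,j)$ lies in $P$ or $B$, so that $ij$ has infinite order. By Lemma \ref{l:rigid}, the non-trivial powers of $ij$ fix at most one $B$-vertex between them. If they fix one, the commensurator fixes it too, and so equals the corresponding conjugate of $B$. If not, they fix only the vertex $P$, and the commensurator is $E_P(i,j)$. A pair of $P$ falls in the first case only if $E_P(i,j)$ is conjugate to some $D_\tau$. This proves (ii) and shows that $P'$ is good.

Finally, a subgroup $X$ as in (iii) fixes exactly one node of $\cT$. It lies in no edge group of $\cS$, so it fixes exactly one vertex of $\cS$. This gives (iii).
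\end{proof}

We also need the group $P_{-1}=\sg t\ast F(\Sigma_0)$. The argument for (i), applied to the tree of this free product, shows that $P_{-1}$ is good. We declare all its pairs to be fresh.

\begin{defn}
A list is \emph{admissible} in $P_{-1}$, $\Phi^\circ(P)$ or $\Phi(P)$ if it is separated in that group and all the pairs $(t,t^{v_\tau})$ are fresh there.
\end{defn}

\section{Contraction}\label{s:contraction}

For a group generated by $\Sigma$, the \emph{standard alphabet} consists of $t$ with weight $0$, the letters of $\Sigma_0^{\pm1}$ with weight $1$, and all elements of $D_\tau$ with weight $\tau$, for $\tau\in J$. We include these last letters because $D_\tau$ is exponentially distorted in $Q$, being conjugate into $B$.

Throughout this section, $P\to\bar P$ is an epimorphism of good groups which is the identity on $\Sigma$. We assume that the list is separated in both groups and that $\Phi(P)$ is defined. Bars denote objects built from $\bar P$, and all paths are taken in the trees for $\bar P$.

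\begin{prop}\label{p:contract}
Use the standard alphabets.
\begin{enumerate}
\item If $P\to\bar P$ is $\sigma$-injective, then $\Phi(P)\to\Phi(\bar P)$ is $2\sigma$-injective on words over $\Sigma$. If the list is admissible in $\Phi(\bar P)$, then this map is $2\sigma$-injective.
\item Suppose the list is admissible in $\Phi(\bar P)$. Let $(i,j)$ be a pair of $\Phi(\bar P)$ which is neither fresh nor conjugate into $B$. Then it is conjugate to $\phi(i',j')$ for some pair of $\bar P$ with $\|i'\|+\|j'\|\leq\frac12(\|i\|+\|j\|)$.
\end{enumerate}
\end{prop}

To handle high powers of translations, we measure a reduced word by its heaviest letter. We treat the two trees in turn.

\subsection{The tree $\cS$}

We write elements of $Q$ using two kinds of letters. A \emph{$P$-letter} is a word over the standard alphabet of $P$, with its weight multiplied by $\lambda$. A \emph{connector} is either a non-trivial element of $\Gamma$, of weight $0$, or an element $c_\tau bc_{\tau'}^{-1}\notin P$, of weight $\lambda(\tau+\tau')$, where $b\in B$ and $\tau,\tau'\in J\cup\{0\}$. An element $c_\tau bc_{\tau'}^{-1}$ lying in $P$ belongs to $D_\tau$, and is a $P$-letter of no greater weight.

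A word in these letters traces a path from the base $P$-vertex, with each connector traversing two edges. An \emph{$\cS$-chain} is a word with no two adjacent $P$-letters whose path is a geodesic. Its \emph{size} is the largest weight of a letter. We take the $\cS$-chains, weighted by size, as our alphabet for $Q$. The words of sign $1$ then form an adapted alphabet for $H$.

\begin{lem}\label{l:S}
Suppose that a product of $\cS$-chains of total size $\mu$ represents an element of $\bar P$. Then this element has standard norm at most $2\mu/\lambda$. If $P\to\bar P$ is $\sigma$-injective, then $Q\to\bar Q$ is $(\lambda\sigma/3)$-injective.
\end{lem}
\begin{proof}
Cut the closed path at its visits to the base vertex. The word becomes a product of $P$-letters and excursions. An excursion leaves and returns along the same edge, so it represents an element of that edge group. Replace it by this element, whose weight is at most that of the first connector of the excursion. Each chain visits the base vertex at most once. So it contributes at most one $P$-letter and begins at most one excursion, and we obtain a $P$-letter of weight at most $2\mu$.

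Suppose that $3\mu/\lambda\leq\sigma$. We show by induction on length that these replacements are valid in $Q$. An excursion has the form $\gamma_0w_1\gamma_1\cdots w_l\gamma_l$. Here the $\gamma_i$ are the connectors through its first $B$- or $\Gamma$-vertex, and each $w_i$ has a closed path and represents an element $d_i$ of an edge group. By induction, $w_i$ is equal in $Q$ to a $P$-letter of weight at most $2\mu$. The equality of this letter with $d_i$ is a relation in $\bar P$ of standard weight at most $3\mu/\lambda$, so it holds in $P$. What remains is a computation in $B$ or $\Gamma$.

If the original word is trivial in $\bar Q$, then the resulting $P$-letter is trivial in $\bar P$, and hence in $P$.
\end{proof}

\subsection{The tree $\cT$}

Now a \emph{$Q$-letter} is a word over our alphabet for $Q$, and an \emph{$M$-letter} is a word over the resulting alphabet for $M(H)$. A \emph{$\cT$-chain} is a single letter, or a word whose letters lie alternately in $\bar Q\setminus\bar H$ and $M(\bar H)\setminus\bar H$. Its \emph{size} is again the largest weight of a letter. The path of a chain, starting from the base node, is a geodesic.

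\begin{lem}\label{l:T}
Suppose that a product of $\cT$-chains of total size $\mu$ represents an element of $\bar Q$. Then it is equal in $\Phi(\bar P)$ to a $Q$-letter of weight at most $19\mu$. If $Q\to\bar Q$ is $60\mu$-injective, this equality holds in $\Phi(P)$.
\end{lem}
\begin{proof}
By Proposition \ref{p:M}(ii) and (iii), we may first convert any $M$-letter lying in $\bar H$ into a $Q$-letter. For a subword $I$, let $\nu(I)$ be the sum, over the given chains $X$, of the size of $X$ multiplied by the number of the following statements which hold: $I$ contains the first letter of $X$; $I$ contains the last letter of $X$; $I$ contains all of $X$. An \emph{excursion} is a subword which begins with an $M$-letter and first returns to its initial node at its last letter.

\begin{claim}
The value $h\in\bar H$ of an excursion $I$ satisfies $\|h\|\leq6\nu(I)$.
\end{claim}
\begin{proof}[Proof of claim]
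We use induction on length. Write $I=m_0w_1m_1\cdots w_lm_l$, where the $m_i$ are the letters passing through the first $M$-vertex. Each $w_i$ represents an element of $\bar H$, and is a product of $Q$-letters and shorter excursions. Call these excursions \emph{children}, and call these $Q$-letters and the $m_i$ \emph{near}. A chain has at most three near letters.

Let $X$ and $X'$ be the chains containing $m_0$ and $m_l$. By symmetry, assume that the size $s$ of $X$ is at least that of $X'$. Apply Proposition \ref{p:M}(ii), with marks $h^{-1}$ and $w_1$. As $m_0\notin\bar H$, we obtain
\[\|h\|\leq\sum_{i=0}^l|m_i|+\sum_{i=2}^l\|w_i\|\leq 3(2s+s^\ast)+6\sum_{I'}\nu(I'),\]
where $s^\ast$ is the total size of the other chains with a near letter, and $I'$ runs over the children in $w_2,\ldots,w_l$.

Since $X$ is geodesic, its last letter lies in $m_0w_1$. Each chain counted by $s^\ast$ lies wholly in $I$, but not wholly in a child. Hence $\nu(I)\geq s+s^\ast+\sum_{I'}\nu(I')$, and the claim follows.
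\end{proof}

The whole word is a product of excursions and of $Q$-letters read at the base node, with at most one such letter from each chain. Replacing each excursion by a word of least weight gives total weight at most $\mu+6\cdot3\mu$.

We show by induction that these replacements hold in $\Phi(P)$. In the notation of the claim, each chain meets at most two of the $w_i$ and contains at most one $m_i$. By induction, the $w_i$ can be replaced in $\Phi(P)$ by words in $H$ of total weight at most $38\mu$. The replacement of $I$ is then a relation in $M(\bar H)$ of weight at most $60\mu$. It holds in $M(H)$ by Proposition \ref{p:M}(iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:contract}]
A letter of $\Sigma_0$ is a $\cT$-chain of size $C_0$, and $t$ is one of size $0$. Suppose that $(t,t^{v})$ is fresh in $\Phi(\bar P)$, where $v=v_\tau$, and put $T=tt^v$. We show that every power of $T$ is a product of $\cT$-chains of total size at most $6C_0\tau$.

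If $v\notin\bar Q$, use Observation \ref{o:merge} to write $v$ in reduced form $q_0m_1q_1\cdots m_lq_l$, with weight at most $C_0\tau$. Then $T=q_l^{-1}wq_l$, where
\[w=(q_ltq_l^{-1})\,m_l^{-1}q_{l-1}^{-1}\cdots m_1^{-1}\,(q_0^{-1}tq_0)\,m_1\cdots q_{l-1}m_l.\]
Conjugates of $t$ lie outside $\bar H$, so each non-zero power of $w$ is a $\cT$-chain of size at most $2C_0\tau$.

If $v\in\bar Q$, apply Observation \ref{o:merge} to the alphabet of $P$-letters and connectors. This writes $T$ as a word in such letters, of weight at most $2C_0\tau$. Reduction and cyclic reduction in $\bar Q$ do not increase weight. So $T=gwg^{-1}$, where $g$ and $w$ each have weight at most $2C_0\tau$ and $w$ is cyclically reduced. Since $T$ is hyperbolic on $\cS$, each power of $w$ is an $\cS$-chain of size at most $2C_0\tau$.

In both cases, the equality expressing $T$ as a conjugate of $w$ is a relation between $\cT$-chains of total size at most $8C_0\tau$.

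(i): By Lemma \ref{l:S}, the map $Q\to\bar Q$ is $(\lambda\sigma/3)$-injective, and $\lambda\sigma/3\geq60\cdot16C_0\sigma$. So by Lemma \ref{l:T}, every relation in $\Phi(\bar P)$ between $\cT$-chains of total size at most $16C_0\sigma$ holds in $\Phi(P)$. This covers words over $\Sigma$ of weight at most $2\sigma$. In the admissible case it also covers the above expressions for $T$ when $\tau\leq2\sigma$. Using these, any word of standard weight at most $2\sigma$ is equal in $\Phi(P)$ to a product of $\cT$-chains of total size at most $12C_0\sigma$, and (i) follows.

(ii): Let $n=\|i\|+\|j\|$, and write each of $i,j$ as a product of $\cT$-chains of total size at most $6C_0n$. Their common fixed node is the midpoint between the base node and its image under $i$, so it lies on the path of $i$. Conjugating by an initial segment of the word for $i$ therefore moves both involutions into $\bar Q$. By Lemma \ref{l:T}, each then has norm at most $19\cdot18C_0n$.

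The new involutions have a common fixed vertex in $\cS$. The one nearest the base vertex lies on the path of one of them, and by assumption it is a $P$-vertex. Conjugate again by an initial segment. By Lemma \ref{l:S}, we obtain two involutions of $\bar P$, each of norm at most $2\cdot3\cdot19\cdot18C_0n/\lambda\leq n/4$.
\end{proof}

\section{Decision procedures}\label{s:decision}

A program $e$ determines a list, where $v_\tau$ is the word over $\Sigma$ (if any) output on the second tape at step $\tau$. We can find $v_\tau$, or learn that $\tau\notin J$, by running $e$ for $\tau$ steps. So the algorithms below may consult the list whether or not $e$ ever produces further output.

Let $P$ be $P_{-1}$, or a group of the form $\Phi^\circ(\cdot)$ or $\Phi(\cdot)$. If $(t,t^v)$ is fresh in $P$ and a word $w$ over $\Sigma$ represents $(tt^v)^a$, then
\begin{equation}\label{e:power}
|a|\leq2C_0\ell(w).
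\end{equation}
Indeed, $(tt^v)^a$ moves each vertex of the relevant tree by at least $|a|$. Each generator or symbol moves the base vertex by at most $2$, and in the case of $\cS$ we use Observation \ref{o:merge}. Hence membership in $\sg{t,t^v}$ reduces to the word problem.

\begin{lem}\label{l:wp}
If the list is admissible in $P$, then the word problem of $\Phi(P)$ or $\Phi^\circ(P)$ is solvable, uniformly in $e$, given that of $P$.
\end{lem}
\begin{proof}
By \eqref{e:power} we can decide membership in the edge groups of $\cS$, and so solve the word problem of $Q$. Proposition \ref{p:M}(i) then solves it in $M(H)$. Membership in $H$ is decided in $Q$ by the sign. It is decided in $M(H)$ by a finite search, using Proposition \ref{p:M}(ii) with the weights $\omega$. Now apply the normal form theorem.
\end{proof}

\begin{prop}\label{p:procedure}
Let $P'=\Phi(P)$, where $P$ is $\Phi(P'')$ or $\Phi^\circ(P'')$ and the list is admissible in both $P$ and $P''$. There is a procedure, depending only on $e$ and using the word problem of $P'$ as an oracle, which does the following in $P'$:
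\begin{enumerate}
\item decides whether $(t,t^v)$ is a fresh pair;
\item for a fresh pair, finds a word $v'$ with $E_{P'}(t,t^v)=\sg{t,t^{v'}}$;
\item for two fresh pairs, decides whether their commensurators are conjugate.
\end{enumerate}
There are also such procedures for $P_{-1}$, and for $\Phi^\circ(P_{-1})$ when the list is admissible in $P_{-1}$.
\end{prop}
\begin{proof}
Through $\phi$, the oracle solves the word problems of $P$ and $P''$. By Observation \ref{o:merge} and \eqref{e:power}, we can compute reduced forms for both trees of $P'$ and both trees of $P$. So we can compute geodesics, translation lengths and segments of axes in these four trees. This gives (i).

\begin{claim}
Given two rigid paths in the same tree of $P'$, we can list the elements which send the first to the second. There are at most two of them.
\end{claim}
\begin{proof}[Proof of claim]
In $\cT$, the problem is to find $h\in H$ with $hmH=m'H$, for given $m,m'\in M(H)\setminus H$. Proposition \ref{p:M}(ii) bounds the $\omega$-norm of $h$, so a finite search suffices. The same method works in the tree $\cT$ of $P$.

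In $\cS$, the problem is to solve $dpd'=p'$ with $d,d'$ in two given edge groups and $p,p'\in P$. By \eqref{e:power}, this is immediate if either edge group is finite. Otherwise it amounts to finitely many equations
\[X^aY^b=g\]
in $P$, where $X$ and $Y$ are non-commensurable products of fresh pairs. By \eqref{e:power}, it is enough to bound one of $a$ and $b$. We use the trees of $P$.

Suppose that $X$ and $Y$ are hyperbolic on the same tree. Their axes are distinct, by Proposition \ref{p:good}(i). If they overlapped for longer than the sum of the translation lengths plus $3$, a commutator of $X^{\pm1}$ and $Y^{\pm 1}$ would fix a rigid path. Having sign $1$, it would be trivial, and the axes would coincide. So for a vertex $o$, we can compute a bounded segment of the axis of $X$ containing the projection of $\sg Yo$. The equation $X^{-a}go=Y^bo$ then bounds $a$.

The same equation bounds $a$ if $X$ is hyperbolic on $\cT$ and $Y$ fixes a node $o$, and the case with $X,Y$ interchanged is symmetric. If $X$ and $Y$ fix the same node, they are both hyperbolic on its copy of $\cS$, and we have already dealt with this. Finally, suppose that they fix distinct nodes $o'$ and $o$ respectively. Then $X^a$ sends the initial rigid path of $[o',o]$ to that of $[o',go]$, so we can compute the only candidate for $X^a$.
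\end{proof}

Let $T=tt^v$ and $T'$ be the products of two fresh pairs of this form. If exactly one of them is hyperbolic on $\cT$, their commensurators are not conjugate. If neither is, any conjugator lies in $Q$. So we may work in a single tree, on which both are hyperbolic.

Fix a rigid path on the axis of $T$. An element sending this axis to the axis of $T'$ can be multiplied by a power of $T'$ so that it sends our path into a fixed finite segment. The claim lists all candidates. A candidate $g$ sends axis to axis if and only if $gTg^{-1}$ commutes with $T'$. By Proposition \ref{p:good}(i), this gives (iii).

Taking $T'=T$, we obtain generators of $E_{P'}(t,t^v)$. From their action on the axis we find a reflection generating this dihedral group together with $t$. This reflection is conjugate to $t$, so a search finds $v'$.

For the last statement, use the tree of the free product $P_{-1}$ wherever a tree of that group is needed. Its edges have trivial stabilisers and serve as rigid paths.
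\end{proof}

\section{The main theorem}\label{s:main}

\subsection{The program}

Let $e$ be any program. Write down the presentation of $\Phi^\circ(P_{-1})$ given in Section \ref{s:good}, using the list of $e$, whether or not this list is separated. Its relators are those of $Q$ and $W$, together with $y_n=u_n$. Eliminate all generators outside $\Sigma$. We obtain a set $\cE_e$ of relators over $\Sigma$, each of sign $1$, which is recursively enumerable uniformly in $e$. Define
\[P_0=\sg{\Sigma\mid\cE_e},\qquad P_{k+1}=\sg{\Sigma\mid\cE_e,\ \cZ_e,\ \phi(w)\text{ for each relation }w\text{ of }P_k}\quad(k\geq0).\]
Each $P_{k+1}$ is a quotient of $P_k$. Let $P_\infty$ be the direct limit.

Modulo $t^2$, each $w\in\cE_e$ is a product of words $x^{\pm1}$ and $tx^{\pm1}t$ with $x\in\Sigma_0$. Each of these finitely many words is some $y_n$. Let $\rho_w$ be the corresponding product of the $u_n$, which is a positive word.

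By the recursion theorem, there is a program $e$ which runs the following two processes in parallel.

\smallskip\noindent\textbf{Process 1.} For each $w\in\cE_e$ with $\rho_w$ non-empty, output on the first tape a word $r$ with $\delta(r)=\rho_w$, using Lemma \ref{l:write}.

\smallskip\noindent\textbf{Process 2.} Treat each word $v$ over $\Sigma$ in turn, as follows.
\begin{enumerate}[label=(\alph*)]
\item For $k=1,2,\ldots$, run the procedure of Proposition \ref{p:procedure} for $P_k$, answering its queries by the algorithm obtained by iterating Lemma \ref{l:wp}. Ask whether $(t,t^v)$ is a fresh pair. If so, find $v'$, and ask whether $\sg{t,t^{v'}}$ is conjugate to one of the groups $D_\tau$ output so far. Stop at the first $k=k(v)$ for which all oracle queries have length at most $2^{k-1}$.
\item If the pair is fresh and no such conjugacy was found, check for each $i$ with $-1\leq i\leq k(v)$ that the earlier outputs, together with $v'$, are admissible in $P_i$. If all checks succeed, output $v'$ on the second tape.
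\end{enumerate}

Fix this $e$. We do not yet know that the algorithms used in Process 2 are correct, or that they halt.

The effect of Process 1 is as follows. Let $k\geq0$, and suppose that $P_k$ is good and the list is separated in it. The words $\rho_w$ represent the elements $w\in P_k\cap H$, which are trivial. So $H$ satisfies $e$, and comparing presentations gives $P_{k+1}=\Phi(P_k)$. The same reasoning applies to $P_\infty$.

\begin{lem}\label{l:induction}
For each $k\geq-1$, the group $P_k$ is good and the whole list is admissible in $P_k$. For $k\geq0$, the map $P_k\to P_{k+1}$ is $2^{k-1}$-injective.
\end{lem}
\begin{proof}
The checks in $P_{-1}$ are correct, so the list is admissible there. Hence $P_0=\Phi^\circ(P_{-1})$ is good, the checks in $P_0$ are correct, and the list is admissible in $P_0$.

Let $k\geq0$. Assume the first statement up to $P_k$, and the second up to $P_{k-1}\to P_k$. Then $P_{k+1}=\Phi(P_k)$ is good, and the algorithms for $P_i$ are correct for all $i\leq k+1$. The map $P_k\to P_{k+1}$ is $2^{k-1}$-injective on words over $\Sigma$. For $k=0$ this is trivial, and for $k\geq1$ it is Proposition \ref{p:contract}(i).

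We show that each initial part of the list is admissible in $P_{k+1}$. Let its last word $v'$ come from $v$, and assume the result for the earlier words. If $k(v)\geq k+1$, admissibility was checked in step (b). If $k(v)\leq k$, the queries in the last run of step (a) have length at most $2^{k(v)-1}$, so they have the same answers in $P_{k(v)}$ and $P_{k+1}$. That run is therefore also a run of the procedure for $P_{k+1}$, and its conclusions hold there.

So the list is admissible in $P_{k+1}$. Proposition \ref{p:contract}(i) now gives $2^{k-1}$-injectivity for the full standard alphabet, the case $k=0$ again being trivial.
\end{proof}

\begin{lem}\label{l:limit}
The group $P_\infty$ is good, the list is admissible in it, and $P_\infty=\Phi(P_\infty)$. Each fresh pair of $P_\infty$ is conjugate into some $D_\tau$.
\end{lem}
\begin{proof}
Any finite set of equations holding in $P_\infty$ holds in some $P_k$. So all involutions are conjugate to $t$, and a pair $(i,j)$ lifts to a pair of $P_k$ for large $k$. Hence $ij$ has infinite order, and $E_{P_\infty}(i,j)$ is the direct limit of the groups $E_{P_k}(i,j)$.

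Each $E_{P_k}(i,j)$ has a unique embedding in $B$ sending $(i,j)$ to $(t,t')$. Indeed, the image of $g$ is determined by the images of $i^g$ and $j^g$, and these are determined by the commensurability of $ii^g$ and $ij^g$ with $ij$. Every non-trivial normal subgroup of $E_{P_k}(i,j)$ contains a non-trivial power of $ij$. So the maps in the direct system are injective, the embeddings are compatible, and $P_\infty$ is good.

A failure of admissibility in $P_\infty$ would be witnessed by finitely many equations, and so would occur in some $P_k$. Thus the list is admissible, and $P_\infty=\Phi(P_\infty)$.

We now show that Process 2 never stalls. For a given $v$, each run in step (a) halts, by Lemma \ref{l:induction}. The procedure also halts with the oracle for $P_\infty$, having made finitely many queries. For large $k$, these queries have length at most $2^{k-1}$ and have the same answers in $P_k$. So $k(v)$ exists. By Lemma \ref{l:induction}, the conclusions of step (a) are true in $P_\infty$.

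If step (b) is reached, the extended list is thus admissible in $P_\infty$. It is then admissible in each $P_i$: freshness and non-conjugacy lift to $P_i$, and $E_{P_i}(t,t^{v'})$ embeds in $E_{P_\infty}(t,t^{v'})=\sg{t,t^{v'}}$. So the checks succeed and $v'$ is output. Since every pair is conjugate to some $(t,t^v)$, the last assertion follows.
\end{proof}

\subsection{The group}

By Lemma \ref{l:limit}, the map $\phi$ is an injective endomorphism of $P_\infty$. Let
\[G=\sg{P_\infty,s\mid x^s=\phi(x)\text{ for }x\in\Sigma}.\]

\begin{proof}[Proof of Theorem \ref{t:main}]
We have $\Gamma\leq Q\leq P_\infty\leq G$.

\emph{$G$ is finitely presented.} Consider the following finite set of relations, all of which hold in $G$:
\begin{itemize}
\item $t^2=1$, the relations of $W$, and $\cZ_e$;
\item $u_n=\phi(y_n)$, for the finitely many words $y_n$ used to define the $\rho_w$;
\item $x^s=\phi(x)$ for $x\in\Sigma$.
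\end{itemize}
By Observation \ref{o:rope}, they imply $\rho_w=1$ for each $w\in\cE_e$. Hence they imply $\phi(w)=1$, and so $w=1$. Since $\phi$ is conjugation by $s$, induction on $k$ shows that they imply all relations of each $P_k$. So they present $G$.

\emph{$G$ is transitive on its pairs.} All involutions lie in $\bigcup_{a\geq0}s^aP_\infty s^{-a}$, so each pair is conjugate into $P_\infty$. There it satisfies $\|i\|+\|j\|\geq1$, as $t$ is the only involution of norm $0$. Applying Proposition \ref{p:contract}(ii) repeatedly, with $P=\bar P=P_\infty$, we see that the pair is conjugate in $G$ to a fresh pair or to a pair of $B$. A fresh pair is conjugate into some $D_\tau$ by Lemma \ref{l:limit}, and $D_\tau^{sc_\tau}\leq B$. So every pair is conjugate into $B$, and hence to $(t,t')$.

\emph{$E_G(t,t')=B$.} Put $B_a=\phi^a(B)$. By Proposition \ref{p:good}(ii) and induction, $B_a$ is the commensurator of $\sg{\phi^a(tt')}$ in $P_\infty$. By Proposition \ref{p:good}(iii) and induction, if $B_a^p=B_b$ with $p\in P_\infty$, then $a=b$ and $p\in B_a$.

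Any $g\in G$ can be written as $s^aps^{-b}$ with $p\in P_\infty$ and $a,b\geq0$. If $g$ commensurates $\sg{tt'}$, then $\phi^a(tt')^p$ is commensurable with $\phi^b(tt')$, so $B_a^p=B_b$. Hence $a=b$ and $g\in s^aB_as^{-a}=B$.

In particular, only the identity centralises both $t$ and $t'$. As $tt'$ has infinite order, $G$ is sharply $2$-transitive of characteristic $0$ on its set of involutions.

\emph{$G$ is non-split.} A non-trivial abelian normal subgroup $A$ would be transitive on the involutions. Taking $a\in A$ with $t^a=t'$, we would have $tt'=[t,a]\in A$, and so $A\leq E_G(t,t')=B$. Then all involutions would lie in $B$, and sharpness would give $G=B$. But $B$ is not finitely generated.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:wp}]
One direction is Theorem \ref{t:main}. For the other, we use Kuznetsov's familiar argument. Let $G$ be a finitely presented sharply $2$-transitive group of characteristic $0$, and fix a pair $(i,j)$ in $G$. An element $g$ is non-trivial exactly when $i^g\neq i$ or $j^g\neq j$, that is, when $(i,i^g)$ or $(j,j^g)$ is conjugate to $(i,j)$. This condition is recursively enumerable, as is the condition $g=1$. So $G$ and its finitely generated subgroups have solvable word problem.
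\end{proof}

\section{Further questions}\label{s:questions}

The sign homomorphism and the stable letter $s$ both play an essential part in our construction. So we do not reach the following strengthening, suggested by \cite{AT23}.

\begin{question}
Is there a finitely presented simple sharply $2$-transitive group of characteristic $0$?
\end{question}

In odd characteristic $p$, one must also impose that every translation has order $p$. A version of Proposition \ref{p:contract} for the periodic quotients of \cite{AAT25} would seem to be the main missing step.

\begin{question}
For which odd primes $p$ is there a finitely presented non-split sharply $2$-transitive group of characteristic $p$?
\end{question}

The sharply $3$-transitive case of Question \ref{q:main} depends on a more basic problem, posed in \cite[Section 4.3]{Ten26}.

\begin{question}
Does any non-split sharply $3$-transitive group have characteristic other than $2$?
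\end{question}

\begin{thebibliography}{BORS02}
\bibitem[AAT25]{AAT25} M. Amelio, S. Andr\'e and K. Tent, Non-split sharply 2-transitive groups of odd positive characteristic, \emph{Int. Math. Res. Not.} 2025, no. 19, rnaf294.
\bibitem[AG24]{AG24} S. Andr\'e and V. Guirardel, Finitely generated simple sharply 2-transitive groups, \emph{Compos. Math.} 160 (2024), 1941--1957.
\bibitem[AT23]{AT23} S. Andr\'e and K. Tent, Simple sharply 2-transitive groups, \emph{Trans. Amer. Math. Soc.} 376 (2023), 3965--3993.
\bibitem[BORS02]{BORS02} J.-C. Birget, A. Yu. Ol'shanskii, E. Rips and M. V. Sapir, Isoperimetric functions of groups and computational complexity of the word problem, \emph{Ann. of Math.} 156 (2002), 467--518.
\bibitem[Hig61]{Hig61} G. Higman, Subgroups of finitely presented groups, \emph{Proc. Roy. Soc. Ser. A} 262 (1961), 455--475.
\bibitem[LS77]{LS77} R. C. Lyndon and P. E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.
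\bibitem[NS25]{NS25} J. de la Nuez Gonz\'alez and R. Sullivan, Two generalisations of sharp $k$-transitivity, arXiv:2502.11166.
\bibitem[Ope26]{Ope26} OpenAI, Finite algebraic envelopes and the Boone--Higman conjecture, preprint, 2026.
\bibitem[OS02]{OS02} A. Yu. Ol'shanskii and M. V. Sapir, Non-amenable finitely presented torsion-by-cyclic groups, \emph{Publ. Math. IH\'ES} 96 (2002), 43--169.
\bibitem[Rip82]{Rip82} E. Rips, Subgroups of small cancellation groups, \emph{Bull. London Math. Soc.} 14 (1982), 45--47.
\bibitem[Rog67]{Rog67} H. Rogers, \emph{Theory of recursive functions and effective computability}, McGraw-Hill, 1967.
\bibitem[RST17]{RST17} E. Rips, Y. Segev and K. Tent, A sharply 2-transitive group without a non-trivial abelian normal subgroup, \emph{J. Eur. Math. Soc.} 19 (2017), 2895--2910.
\bibitem[RT19]{RT19} E. Rips and K. Tent, Sharply 2-transitive groups of characteristic 0, \emph{J. Reine Angew. Math.} 750 (2019), 227--238.
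\bibitem[Ser80]{Ser80} J.-P. Serre, \emph{Trees}, Springer, 1980.
\bibitem[Ten26]{Ten26} K. Tent, From the Cherlin--Zilber Conjecture via sharply 2-transitive groups to the Burnside problem, arXiv:2606.18207.
\bibitem[TZ16]{TZ16} K. Tent and M. Ziegler, Sharply 2-transitive groups, \emph{Adv. Geom.} 16 (2016), 131--134.
\bibitem[Wag24]{Wag24} F. Wagner, Malnormal subgroups of finitely presented groups, arXiv:2404.00841.
\end{thebibliography}

\end{document}
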